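\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\id{\mathrm{id}}\def\rel{\mathrm{rel}}\def\mix{\mathrm{mix}}\def\TV{\mathrm{TV}}
\def\ep{\varepsilon}

\begin{document}
\title{Cutoff for random walks on finite groups of quasi-polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study symmetric random walks on a finite group $G$ whose Cayley graph has diameter $D$ and satisfies $\log|G|\le c(\log D)^3/\log\log D$. For solvable $G$, and for any generators with weights at least $D^{-c}$, we prove that total variation cutoff is equivalent to the product condition. The same holds for all finite groups under a mild hypothesis on the composition factors, which Babai's conjecture would make redundant. A diverging multiplicity of the spectral gap forces cutoff, and the whole mixing profile is that of a Brownian motion on a flat torus. The proof rests on a structure theorem: $G$ has a normal subgroup $K$ such that $G/K$ has diameter at most $D^{\ep}$ and $[K,K]$ has diameter at most $D^{1/2+\ep}$. For this theorem the bound on $\log|G|$ is optimal up to the constant $c$.
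\end{abstract}
\maketitle

\section{Introduction}

The aim of this paper is to characterize cutoff on finite groups that need not be nilpotent, for arbitrary symmetric generating sets. The \emph{product condition} $t_\rel\ll t_\mix$ is necessary for cutoff of a reversible chain, and Peres \cite{Per} proposed that it is also sufficient in natural families. Hermon, Huang and Salez \cite{HHS} recently confirmed this for nilpotent groups under a degree condition, by reducing the walk to the Abelianization. Our main result, Theorem~\ref{thm:cutoff}, replaces nilpotency by a condition on the volume and the diameter. It covers solvable groups of any derived length, and many non-solvable groups.

We first fix notation. Throughout, $G$ is a finite group and $\mu$ is a symmetric probability measure on $G$ with generating support $S$. Put $\mu_*:=\min_{s\in S}\mu(s)$, and let $D$ be the diameter of the Cayley graph of $(G,S)$. Let $\Delta$ be the largest diameter of a connected Cayley graph of a non-Abelian composition factor of $G$, with $\Delta:=1$ if $G$ is solvable. Our results are stated under the growth condition
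\begin{equation}\tag{GC}\label{GC}
\log|G|\le c\,\frac{(\log D)^3}{\log\log D}
\qquad\text{and}\qquad
\log\Delta\le\frac{\log D}{(\log\log D)^3}.
\end{equation}
If we write $|G|=D^d$, the first inequality lets the growth exponent $d$ be of order $(\log D)^2/\log\log D$. The second is void for solvable groups. For large $D$ it follows from the first whenever the composition factors of Lie type have bounded rank, by \cite{HS,BGT,PySz}. It would follow from the first for every finite group under Babai's conjecture \cite{BS} that non-Abelian simple groups have polylogarithmic diameter.

\medskip\noindent\textbf{Reduction to a flat torus.}
Outside nilpotent groups of small step, the Abelianization need not govern the walk, and it may be trivial. Theorem~\ref{thm:structure} supplies a replacement. There is a normal subgroup $K$ for which both $G/K$ and $[K,K]$ are much smaller in diameter than $G$, so that all slow motion takes place in the Abelian section $K/[K,K]$. Theorem~\ref{thm:torus} then identifies the mixing profile with that of a Brownian motion on a flat torus, whose dimension may diverge. The cutoff criterion follows from Salez's theorem on diffusions \cite{Sal}.

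\medskip\noindent\textbf{Optimality of \eqref{GC}.}
The exponent $3$ has an arithmetic source. At most about $d$ directions are slow, and an integer matrix of size $d$ can have finite order as large as $\exp(\sqrt{d\log d})$. This reaches a power of $D$ when $d$ is of order $(\log D)^2/\log\log D$. Example~\ref{ex:sharp} shows that Theorem~\ref{thm:structure} fails when $c$ is replaced by a large constant.

\medskip\noindent\textbf{Scope.}
We do not claim that \eqref{GC} is optimal for the cutoff criterion itself, and our results say nothing about expanders. For nilpotent groups of small step, \cite{HHS} allows larger groups and non-symmetric measures, so neither result contains the other.

\section{Statements of our results}

\subsection{Definitions and notation}
Let $|g|$ be the word length of $g$ with respect to $S$, and let $B(r):=\{g:|g|\le r\}$. We write $\pi_F$ for the uniform measure on a set $F$, and $\pi:=\pi_G$. Let $(X_t)$ be the rate-$1$ walk driven by $\mu$ from the identity, let $\mu_t$ be the law of $X_t$, and set
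\[
d_\mu(t):=\|\mu_t-\pi\|_\TV,\qquad t_\mix(\mu,\ep):=\inf\{t:d_\mu(t)\le\ep\},\qquad t_\mix(\mu):=t_\mix(\mu,1/4).
\]
The relaxation time $t_\rel(\mu)$ is the inverse of the spectral gap. We use the same notation for a Brownian motion $W$ on a flat torus. A sequence of walks exhibits \emph{cutoff} if $t_\mix(\mu,1-\ep)/t_\mix(\mu,\ep)\to1$ for each $\ep\in(0,1)$. The sequence index is suppressed, and $C$ denotes absolute constants.

\subsection{Main results}
The first result is purely geometric.

\begin{thm}[Structure of the Cayley graph]\label{thm:structure}
For every $\ep\in(0,1/2)$ there are $c,D_0>0$ with the following property. If $D\ge D_0$ and \eqref{GC} holds, then $G$ has a normal subgroup $K$ such that
\[
G=B(D^\ep)K\qquad\text{and}\qquad [K,K]\subseteq B(D^{1/2+\ep}).
\]
\end{thm}

For the remaining statements, fix an absolute constant $c\le1/100$ for which Theorem~\ref{thm:structure} holds with $\ep=1/100$, and let $K$ be the resulting subgroup. We call a sequence of pairs $(G,\mu)$ \emph{admissible} if $D\to\infty$, \eqref{GC} holds, and $\mu_*\ge D^{-c}$.

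\begin{thm}[Reduction to a flat torus]\label{thm:torus}
Along an admissible sequence, there are Brownian motions $W$ on flat tori such that
\[
\sup_{t\ge0}|d_\mu(t)-d_W(t)|\to0\qquad\text{and}\qquad t_\rel(W)\le(1+o(1))\,t_\rel(\mu).
\]
Moreover, $t_\rel(\mu)$ eventually equals the relaxation time of the projected walk on $G/[K,K]$.
\end{thm}

\begin{thm}[The product condition characterizes cutoff]\label{thm:cutoff}
An admissible sequence exhibits cutoff if and only if $t_\rel(\mu)\ll t_\mix(\mu)$. For each fixed $\ep\in(0,1/2)$,
\begin{equation}\label{eq:window}
t_\mix(\mu,\ep)-t_\mix(\mu,1-\ep)\lesssim_\ep\sqrt{t_\mix(\mu)\,t_\rel(\mu)}.
\end{equation}
\end{thm}

Since $t_\mix\lesssim D^2\log|G|/\mu_*$, this applies to all bounded-degree Cayley graphs of solvable groups with $|G|\to\infty$ and $\log|G|\le(\log t_\mix)^{3-\alpha}$, for any fixed $\alpha>0$.

Diaconis \cite{Dia} suggested that cutoff is caused by a high multiplicity of the second eigenvalue. For admissible sequences this is a theorem.

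\begin{corollary}[Multiplicity forces cutoff]\label{cor:mult}
An admissible sequence exhibits cutoff whenever the multiplicity of the spectral gap tends to infinity. In particular, it does so whenever the least dimension of a nontrivial irreducible representation of $G$ tends to infinity.
\end{corollary}

\subsection{Organization of the paper}
Section~\ref{s:disc} contains two examples and a discussion of earlier work. Theorem~\ref{thm:structure} is proved in Section~\ref{s:geom} and Theorem~\ref{thm:torus} in Section~\ref{s:torus}. Section~\ref{s:cutoff} derives Theorem~\ref{thm:cutoff} and Corollary~\ref{cor:mult}.

\section{Discussion of results and related work}\label{s:disc}

\subsection{An application}
Corollary~\ref{cor:mult} gives cutoff without any computation of mixing or relaxation times.

\begin{exam}
Fix $\alpha\in(0,1)$, and let $G=\{z\in\ZZ_n^m:\sum_iz_i=0\}\rtimes A_m$, where $m\to\infty$ and $m\le(\log n)^{2-\alpha}$. Let $S$ be any symmetric generating set of size $n^{o(1)}$ whose translation parts have entries in $[-n^{1-\alpha},n^{1-\alpha}]$. Then the simple random walk exhibits cutoff.
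\end{exam}

Indeed, $D\ge n^\alpha/3$ and $\log|G|\le2(\log n)^{3-\alpha}$, so the sequence is admissible. For large $m$, each nontrivial character of the translation subgroup has an $A_m$-orbit of size at least $m$. Hence every nontrivial irreducible representation of $G$ has dimension at least $m-1$.

\subsection{Discussion of the growth condition}
The next example is nilpotent and metabelian.

\begin{exam}[Sharpness of \eqref{GC}]\label{ex:sharp}
There are Cayley graphs with $D\to\infty$ and $\log|G|\le C(\log D)^3/\log\log D$ such that, for every normal subgroup $K$, either $G/K$ has diameter $D^{1-o(1)}$ or $[K,K]$ contains an element of length $D^{1-o(1)}$.
\end{exam}

Let $p$ range over the odd primes up to $y$, and put $n:=\prod_pp$, so that $\log n\asymp y$. Let $q_p$ be the least power of $p$ with $q_p\ge n$, and take
\[
G:=\prod_p\ \ZZ_{q_p}\wr\ZZ_p .
\]
The generators are the simultaneous shift of all the cycles $\ZZ_p$, one unit lamp move for each $p$, and their inverses. There are at most $y^2$ lamps, and each can be set in $2yn$ steps. Thus $(n-1)/2\le D\le3y^3n$. Also $\log|G|\lesssim y\sum_pp\lesssim y^3/\log y$, which is the stated bound.

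If $K$ has trivial image in $\prod_p\ZZ_p=\ZZ_n$, then $G/K$ has diameter at least $(n-1)/2$. Otherwise some $g\in K$ shifts some cycle $\ZZ_p$ by $j\ne0$. Let $(e_i)$ be the standard basis of the lamps on this cycle. By normality $K$ contains $(g-1)e_0$, so $[K,K]$ contains $(g-1)^2e_0=e_0-2e_j+e_{2j}$. The multiple of this vector by $(n-1)/2$ has length at least $(n-1)/2$.

\subsection{Related work}

\subsubsection{Cutoff criteria on groups}
The closest result is that of \cite{HHS}, and we follow its plan: remove a normal subgroup of small diameter, approximate the rest by a Brownian motion, and apply \cite{Sal}. Its dihedral example already shows that one must pass to a proper subgroup $K$. Blachar, Hermon and Salez \cite{BHS} proved that the product condition suffices on Abelian groups of at most logarithmic degree, and that it fails slightly beyond. For conjugacy-invariant walks see \cite{PS,Hua}.

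\subsubsection{Cayley graphs of large diameter}
Diaconis and Saloff-Coste \cite{DSC94} showed that moderate growth with bounded parameters excludes cutoff; see \cite{Guo} for vertex-transitive graphs. The interesting case here is therefore $d\to\infty$. For bounded $d$, the structure of the group and the convergence of its Cayley graphs to tori are due to Breuillard and Tointon \cite{BT} and to Benjamini, Finucane and Tessera \cite{BFT}. The finitary Gromov theorem of Shalom and Tao \cite{ST} allows exponents up to a small power of $\log\log D$. These results need no hypothesis on composition factors. Eberhard, Maini, Sabatini and Tracey \cite{EMST} bound the diameter of any finite group in terms of its composition factors and Abelian sections.

\subsubsection{Borrowed tools}
Short generating sets along a normal series go back to Milnor, and are central to \cite{EMST}. Dobrowolski's theorem is used in a related way in \cite{ST}. The square-root bound for commutators appears in \cite{BT,HHS}, and Lemma~\ref{lem:smooth} is a standard entropy estimate, as in \cite{BDKY}. The main new step is the construction of $K$ in Section~\ref{s:slow}.

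\section{Geometry of Cayley graphs---Proof of Theorem \ref{thm:structure}}\label{s:geom}

In this section $\ep$ is fixed, \eqref{GC} holds, and $D$ is large. Set
\[
N:=\lceil\log_2|G|\rceil,\qquad k:=\lceil 3N/\log_2D\rceil,\qquad Q:=D^{\ep/5},\qquad r:=Q^3\sqrt D .
\]
Then $3\le k\le N$ and $N\to\infty$, while every fixed power of $N$ is $o(Q)$. Characters take values in $\RR/\ZZ$. The \emph{lift} of $\theta\in\RR/\ZZ$ is its representative in $(-1/2,1/2]$, and $\|\theta\|$ is the absolute value of the lift. Induction on $n$ gives
\begin{equation}\label{eq:mult}
\|j\theta\|\le\beta\le\tfrac14\ \text{ for }1\le j\le n\qquad\Longrightarrow\qquad\|\theta\|\le\beta/n.
\end{equation}

\subsection{Preliminaries}
We use four published results.
\begin{itemize}
\item[(R1)] A solvable group of order at most $2^N$ has derived length at most $C\log N$ \cite{Gla}.
\item[(R2)] Suppose that all connected Cayley graphs of the non-Abelian simple groups $T_1,\dots,T_m$ have diameter at most $\Delta$. Then those of $\prod_iT_i$ have diameter at most $Cm^3\Delta^2$ \cite[Lemma 5.4]{BS}.
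\item[(R3)] A nonzero algebraic number of degree at most $N$ that is not a root of unity has logarithmic Weil height at least $1/(CN^2)$. This is a weak form of \cite{Dob}.
\item[(R4)] A torsion element of $GL_k(\ZZ)$ has order at most $\exp(C\sqrt{k\log k})$ \cite{LN}.
\end{itemize}

\begin{lemma}\label{lem:elem}
\begin{itemize}
\item[(a)] The normal closure of $T\subseteq G$ is generated by the elements $h^{-1}th$ with $t\in T$ and $|h|\le N$.
\item[(b)] Let $V$ be a group with a word metric, and let $U\trianglelefteq V$ be such that $V/U$ has diameter at most $\rho$. Then an element of $U$ of length $j$ is a product of $j$ elements of $U$ of length at most $2\rho+1$.
\item[(c)] A subset $Y$ of an Abelian group of order at most $2^N$ contains $b_1,\dots,b_n$, with $n\le N$, such that each element of $Y$ is a combination of the $b_j$ with coefficients in $\{0,\pm1\}$.
\end{itemize}
\end{lemma}

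\begin{proof}
(a) The subgroups generated by the conjugates with $|h|\le j$ increase with $j$. Two consecutive ones agree for some $j\le N$, and that subgroup is normalized by $S$. (b) Between consecutive letters, insert $\sigma^{-1}\sigma$, where $\sigma$ is a shortest representative of the coset of the prefix. (c) Take a maximal subset of $Y$ whose subset sums are distinct.
\end{proof}

Define characteristic subgroups $G=G_0>G_1>\dots>G_\ell=\{\id\}$ as follows. If $G_i$ is not perfect, let $G_{i+1}:=[G_i,G_i]$, and call the layer $G_i/G_{i+1}$ \emph{Abelian}. If $G_i$ is perfect, let $G_{i+1}$ be the intersection of its maximal normal subgroups. The layer is then a direct product of non-Abelian simple groups, and we call it \emph{semisimple}.

\begin{lemma}\label{lem:series}
We have $(10N)^\ell\le Q$. Each $G_i$ is generated by $Y_i:=G_i\cap B(Q)$. For each semisimple layer, $G_i\subseteq B(Q)G_{i+1}$.
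\end{lemma}

\begin{proof}
We first show that $\ell\le C(\log N)^2$. A nontrivial group with trivial solvable radical has socle $T_1\times\dots\times T_m$, with $T_j$ non-Abelian simple. The kernel of its action on these $m$ factors is solvable modulo the socle, because the outer automorphism groups of simple groups are solvable. The image in $\mathrm{Sym}(m)$ has at most $m/2$ non-Abelian composition factors, because each has order divisible by $4$ and $2^m\nmid m!$. So factoring out the radical and then the socle at least halves the number of non-Abelian composition factors. Hence $G$ has a normal series $(V_j)$ with solvable or semisimple factors, of which at most $1+\log_2N$ are semisimple.

Suppose $G_i$ is perfect and nontrivial, and let $V_j$ be the last term containing it. The image of $G_i$ in $V_j/V_{j+1}$ is nontrivial, perfect and normal. So that factor and the image are both semisimple, and $G_{i+1}\le V_{j+1}$. Thus at most $1+\log_2N$ of our layers are semisimple. By (R1), each run of Abelian layers has length at most $C\log N$. This proves the bound on $\ell$.

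Suppose $G_i$ is generated by elements of length at most $L_i$, where $L_0=1$. For an Abelian layer, Lemma~\ref{lem:elem}(a) lets us take $L_{i+1}=4L_i+2N$. For a semisimple layer, (R2) gives $G_i\subseteq B(CN^3\Delta^2L_i)G_{i+1}$, and Lemma~\ref{lem:elem}(b) lets us take $L_{i+1}=CN^3\Delta^2L_i$. Finally, $(CN^3\Delta^2)^\ell=D^{o(1)}$ by \eqref{GC}, since $\log N\le C\log\log D$.
\end{proof}

\subsection{Characters that stay small under an automorphism}
The next lemma is the origin of the first inequality in \eqref{GC}.

\begin{lemma}\label{lem:freq}
Let $u$ be an automorphism of an Abelian group $A$ with $|A|\le2^N$. Let $\mathcal X$ be a set of characters of $A$, let $\mathcal T\subseteq A$, and let $J\ge N^5$ be an integer. Write $\theta^{\chi,a}_j$ for the lift of $\chi(u^ja)$, and suppose that
\[
|\theta_j^{\chi,a}|\le D^{-1/2}\qquad(\chi\in\mathcal X,\ a\in\mathcal T,\ |j|\le2J).
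\]
Then there is a positive integer $E\le\exp(C\sqrt{k\log k})$ such that, for all $\chi\in\mathcal X$ and $a\in\mathcal T$, the sequence $j\mapsto\theta^{\chi,a}_{Ej}$ agrees on $0\le j\le J/E$ with a real polynomial of degree less than $k$.
\end{lemma}

\begin{proof}
\emph{Step 1: a rank bound.} Let $\mathbf M$ be the matrix with rows $(\chi,i)$ and columns $(a,j)$, where $|i|,|j|\le J$, and with entries $\theta^{\chi,a}_{i+j}$. We claim that its rank is at most $k$.

Take a square submatrix of size $k+1$, and let $a_0,\dots,a_k\in A$ be the elements $u^ja$ that label its columns. Its rows lie in the lattice of vectors congruent modulo $\ZZ^{k+1}$ to $(\psi(a_0),\dots,\psi(a_k))$ for some character $\psi$ of $A$. This lattice contains $\ZZ^{k+1}$ with index at most $|A|$. So the determinant is either zero or at least $2^{-N}$ in absolute value. By Hadamard's inequality it is at most
\[
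\big(\sqrt{k+1}\,D^{-1/2}\big)^{k+1}\le D^{-(k+1)/3}<2^{-N},
\]
which proves the claim.

\emph{Step 2: roots of unity.} Fix $\chi$ and $a$, and drop them from the notation. The $\theta_j$ lie in $|A|^{-1}\ZZ$. By Step 1, the vectors $(\theta_{i+j})_{|i|\le J}$ for $0\le j\le k$ are linearly dependent over $\mathbb Q$. Hence on $[0,J]$ the sequence $\theta$ agrees with a rational linear recurrence sequence whose characteristic roots are nonzero and whose minimal order is some $n\le k$.

Suppose $n\ge1$. Let $\mathbf C$ be the companion matrix of the recurrence, and put $\mathbf H_j:=|A|(\theta_{j+i+i'})_{0\le i,i'<n}$. These are integer matrices with entries bounded by $2^N$. By minimality $m:=\det\mathbf H_0\ne0$, and $\mathbf H_j=\mathbf C^j\mathbf H_0$ for $j:=J-2n$. Therefore $m\mathbf C^j=\mathbf H_j\operatorname{adj}(\mathbf H_0)$ is an integer matrix. Both $m$ and the entries of this matrix are bounded by $n!\,2^{Nn}$.

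For a characteristic root $\zeta$, it follows that $m\zeta^j$ is an algebraic integer all of whose conjugates are bounded by $e^{2N^2}$. Its height thus satisfies
\[
j\,\mathrm{ht}(\zeta)=\mathrm{ht}(\zeta^j)\le\mathrm{ht}(m\zeta^j)+\mathrm{ht}(m)\le4N^2 .
\]
So $\mathrm{ht}(\zeta)\le8N^{-3}$, and $\zeta$ is a root of unity by (R3).

\emph{Step 3: a common period.} Let $\mathcal F$ be the set of roots that occur for at least one pair $(\chi,a)$. It is closed under Galois conjugation. We claim that $|\mathcal F|\le k$. If not, choose $k+1$ of its elements, and pairs $(\chi_l,a_l)_{0\le l\le k}$ for which they occur. For generic reals $x_l,y_{l'}$, all the chosen roots occur in the sequence $\sum_{l,l'}x_ly_{l'}\theta^{\chi_l,a_{l'}}$. Its minimal order $n'$ thus satisfies $k<n'\le k(k+1)^2\le J/2$, and its $n'\times n'$ Hankel matrix is invertible. That matrix is obtained from $\mathbf M$ by taking linear combinations of rows and of columns, contradicting Step 1.

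Let $E$ be the least common multiple of the orders of the elements of $\mathcal F$. It is the order of the companion matrix of $\prod_{\zeta\in\mathcal F}(x-\zeta)\in\ZZ[x]$, so (R4) gives the required bound. On $[0,J]$ we have $\theta_j=\sum_{\zeta\in\mathcal F}p_\zeta(j)\zeta^j$ with $\deg p_\zeta<k$. Hence $\theta_{Ej}=\sum_\zeta p_\zeta(Ej)$.
\end{proof}

\subsection{Slow characters and the subgroup $K$}\label{s:slow}
Consider an Abelian layer. We regard its characters as characters of $G_i$, on which $G$ acts by $(x\chi)(a):=\chi(x^{-1}ax)$. Call $\chi$ \emph{slow} if $\|\chi\|\le1/4$ on $G_i\cap B(r)$.

Let $\chi$ be slow and $a\in Y_i$, and let $\Theta(x)=\Theta_{\chi,a}(x)$ be the lift of $(x\chi)(a)$. If $|x|\le r/4$ and $1\le j\le r/(2Q)$, then $x^{-1}a^jx\in B(r)$. So \eqref{eq:mult} gives
\begin{equation}\label{eq:Theta}
|\Theta(x)|\le Q/r\le D^{-1/2}\qquad(|x|\le r/4).
\end{equation}

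For each Abelian layer, choose a minimal subset of $Y_i$ that generates it. Let $\mathcal G$ be the union of these subsets, so that $|\mathcal G|\le N$. For $g\in\mathcal G$, apply Lemma~\ref{lem:freq} with the following data. The group $A$ is the direct sum of all the Abelian layers, $u$ is induced by $b\mapsto g^{-1}bg$, and $J=\lfloor Q^2\rfloor$. The set $\mathcal X$ consists of all $y\chi$ with $\chi$ slow and $|y|\le r/10$, extended by zero to the other layers. The set $\mathcal T$ consists of the images of all $x^{-1}ax$ with $a\in Y_i$ and $|x|\le r/10$. The hypothesis of the lemma is \eqref{eq:Theta}.

We obtain an integer $E(g)$. By \eqref{GC}, $k\log k\le Cc(\log D)^2$. We choose $c=c(\ep)$ so small that $E(g)\le Q$. Then, for every function $\Theta$ as above and all $x,y\in B(r/10)$,
\begin{equation}\label{eq:poly}
j\longmapsto\Theta\big(xg^{E(g)j}y\big)\ \text{ is a polynomial of degree less than $k$ on }\{0,\dots,8k^2\}.
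\end{equation}

Define $K$ to be the normal closure of $\{g^{E(g)}:g\in\mathcal G\}$. Modulo $K$, each element of an Abelian layer is a product of powers $g^j$ with $0\le j<E(g)$, one for each chosen generator. Going down the series with Lemma~\ref{lem:series}, we get
\begin{equation}\label{eq:top}
G=B(NQ^2+\ell Q)K=B(Q^3)K .
\end{equation}
This is the first assertion of Theorem~\ref{thm:structure}. By Lemma~\ref{lem:elem}(b),
\begin{equation}\label{eq:Y}
\text{each element of $K$ is a product of at most $D$ elements of }Y:=K\cap B(3Q^3).
\end{equation}

\begin{prop}\label{prop:fixed}
Every slow character is fixed by $K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:elem}(a), $K$ is generated by
\[
\mathcal U:=\{h^{-1}g^{E(g)}h:\ g\in\mathcal G,\ |h|\le N\}\subseteq B(2Q^2).
\]
Let $\chi$ be a slow character of $G_i$, let $a\in Y_i$, and write $\nabla_u\Theta(x):=\Theta(xu)-\Theta(x)$. Then
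\begin{equation}\label{eq:cong}
\nabla_{u_1}\cdots\nabla_{u_n}\Theta(x)\equiv\big(x(u_1-1)\cdots(u_n-1)\chi\big)(a)\pmod 1 .
\end{equation}
For $0\le n\le N$, put $\rho_n:=r/12-16k^2Q^2n$, which is at least $r/16$. We claim that
\begin{equation}\label{eq:contract}
|\nabla_{u_1}\cdots\nabla_{u_n}\Theta|\le2^{-n}Q/r\quad\text{on }B(\rho_n),\qquad u_1,\dots,u_n\in\mathcal U.
\end{equation}
The case $n=0$ is \eqref{eq:Theta}. For $n\ge1$, let $\Psi:=\nabla_{u_2}\cdots\nabla_{u_n}\Theta$, let $u_1=h^{-1}g^{E(g)}h$, and let $x\in B(\rho_n)$. Then $\Psi(xu_1^j)$ is a signed sum of terms $\Theta(xh^{-1}g^{E(g)j}hw)$ with $|w|\le2NQ^2$. By \eqref{eq:poly}, it agrees for $0\le j\le8k^2$ with a polynomial $p(j)$ of degree less than $k$.

The points $xu_1^j$ lie in $B(\rho_{n-1})$, so $|p(j)|\le\beta:=2^{1-n}Q/r$ at these integers, by induction. Markov's inequality for polynomials on the interval $[0,8k^2]$ gives
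\[
\max|p'|\le\tfrac14\max|p|\le\tfrac14\big(\beta+\tfrac12\max|p'|\big).
\]
Hence $|p(1)-p(0)|\le\beta/2$, which proves \eqref{eq:contract}.

The values of $\Theta$ lie in $|G|^{-1}\ZZ$, so for $n=N$ the left side of \eqref{eq:contract} vanishes. As $Y_i$ generates $G_i$, \eqref{eq:cong} shows that $(u_1-1)\cdots(u_N-1)\chi=0$ for all $u_1,\dots,u_N\in\mathcal U$.

Suppose now that $\chi$ is not fixed by $K$. Choose a nonzero product $(u_1-1)\cdots(u_n-1)\chi$ with $n$ maximal, so that $1\le n<N$. Put $\chi':=(u_2-1)\cdots(u_n-1)\chi$. By maximality, $(u-1)\chi'$ is fixed by $K$ for every $u\in\mathcal U$. The same therefore holds for $(h-1)\chi'$ for every $h\in K$, and $h\mapsto(h-1)\chi'$ is a nonzero homomorphism on $K$. So for some $a\in Y_i$,
\[
\eta(h):=\big((h-1)\chi'\big)(a)
\]
is a nontrivial character of $K$.

By \eqref{eq:cong} and \eqref{eq:contract}, $\|\eta\|\le2Q/r$ on $K\cap B(r/16)$. This set contains $y^j$ for $y\in Y$ and $1\le j\le\sqrt D/48$. By \eqref{eq:mult}, $\|\eta(y)\|\le192/(Q^2D)$ for $y\in Y$. By \eqref{eq:Y}, $\|\eta\|\le192/Q^2$ on all of $K$. This is a contradiction, since a nontrivial character takes a value of norm at least $1/3$.
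\end{proof}

\begin{lemma}\label{lem:dual}
For each Abelian layer, $[G_i,K]\subseteq B(4N^4r)G_{i+1}$.
\end{lemma}

\begin{proof}
Write $A:=G_i/G_{i+1}$ additively. Apply Lemma~\ref{lem:elem}(c) to the image of $G_i\cap B(r)$, and set $\nu:=\frac12\delta_0+\frac1{4n}\sum_j(\delta_{b_j}+\delta_{-b_j})$. Its Fourier coefficients are
\[
\hat\nu(\chi)=1-\frac1n\sum_j\sin^2\big(\pi\chi(b_j)\big)\in[0,1].
\]
If $\chi$ is not slow, then $\|\chi(b_j)\|>1/(4n)$ for some $j$, and so $\hat\nu(\chi)\le1-1/(4N^3)$. Let $x$ lie in the image of $[G_i,K]$. Slow characters vanish at $x$, by Proposition~\ref{prop:fixed}. Fourier inversion with $T=4N^4$ gives $|A|\,\nu^{*T}(x)\ge1-|A|e^{-N}>0$. Thus $x$ is a sum of at most $T$ elements $\pm b_j$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
It remains to bound word lengths in $M:=[K,K]$. We show by induction that
\begin{equation}\label{eq:ind}
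M\subseteq B(d_i)G_i,\qquad\text{where }d_0:=0\text{ and }d_{i+1}:=6Nd_i+Q^4\sqrt D .
\end{equation}
This suffices, because $d_\ell\le(10N)^\ell Q^4\sqrt D\le D^{1/2+\ep}$. At a semisimple layer the inductive step follows from Lemma~\ref{lem:series}. At an Abelian layer we proceed in three steps.

\emph{From $M$ to $[M,K]$.} Modulo $[M,K]$, the commutator is a bilinear map on $K/M$. By Lemma~\ref{lem:elem}(c) and \eqref{eq:Y}, there are $y_1,\dots,y_n\in Y$, with $n\le N$, such that each element of $K/M$ is a product $\prod_jy_j^{m_j}$ with $|m_j|\le D$. Modulo $[M,K]$, each element of $M$ therefore has the form
\[
\prod_j[y_j,x_j]=\prod_{j,j'}[y_j,y_{j'}]^{m_{jj'}},\qquad x_j\in K,\quad|m_{jj'}|\le D.
\]
Write $|m_{jj'}|=a^2+b$ with $0\le a\le\sqrt D$ and $0\le b\le2\sqrt D$, and use $[y,y']^{a^2+b}\equiv[y^a,y'^a][y,y'^b]$. This gives
\[
M\subseteq B(30N^2Q^3\sqrt D)\,[M,K].
\]

\emph{From $[M,K]$ to $[G_i,K]$.} In this step we work modulo $[G_i,K]G_{i+1}$, so that $G_i$ is central in $KG_i$. By \eqref{eq:ind}, inside a commutator with an element of $KG_i$, each element of $M$ can be replaced by an element of $KG_i$ of length at most $d_i$.

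Each $x\in[M,M]$ is a product of $N$ commutators of elements of $M$. Indeed, by Frobenius's formula the number of such expressions is a positive multiple of $\sum_\psi\psi(x)\psi(\id)^{1-2N}$, summed over the irreducible complex characters of $M$. The linear characters contribute at least $1$, and the others at most $4^{-N}|M|<1$ in absolute value. Hence $[M,M]\subseteq B(4Nd_i)$.

Next, for $y\in K$ the map $h\mapsto[h,y]$ induces an endomorphism of $M/[M,M]$. As $y$ runs over a generating set of $K$, the images of these endomorphisms generate $[M,K]/[M,M]$. We may take at most $N$ generators, all in $Y$. Altogether,
\[
[M,K]\subseteq B(6Nd_i+6NQ^3)\,[G_i,K]\,G_{i+1}.
\]

\emph{From $[G_i,K]$ to $G_{i+1}$.} By Lemma~\ref{lem:dual}, this costs a further length $4N^4Q^3\sqrt D$. The three costs add up to at most $d_{i+1}$, which proves \eqref{eq:ind}.\qed

\section{Reduction to a flat torus---Proof of Theorem \ref{thm:torus}}\label{s:torus}

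Consider an admissible sequence, and put
\[
P:=D^{1/100},\qquad I:=[D^2P^{-5},D^2P^3],\qquad M:=[K,K],\qquad A:=K/M,\qquad H:=G/K.
\]
For large $D$, each of $N$, $1/\mu_*$ and the diameter of $H$ is at most $P$, and $M\subseteq B(P\sqrt D)$.

\subsection{A priori estimates}
The spectral gap is at least $\mu_*/D^2$ \cite{DSC93}, and $2d_\mu(t)\le|G|^{1/2}e^{-t/t_\rel(\mu)}$. In the other direction, the Carne--Varopoulos bound \cite[Theorem 13.4]{LyP} states that $\mu^{*j}(x)\le2e^{-|x|^2/(2j)}$. By time $t=D^2P^{-4}$ the walk has made at most $2t$ steps with high probability, so
\[
\P(|X_t|>D/P)\le2|G|e^{-P^2/4}+o(1)=o(1).
\]
Placing disjoint balls along a geodesic shows that $\pi(B(D/P))\le3/P$. Consequently
\begin{equation}\label{eq:apriori}
d_\mu(D^2P^{-4})\to1,\qquad d_\mu(D^2P^2)\to0,\qquad D^2P^{-5}\le t_\rel(\mu)\le D^2P .
\end{equation}

\begin{lemma}\label{lem:smooth}
For $g\in G$ and $t>0$, we have $\|\delta_g*\mu_t-\mu_t\|_\TV\le|g|P/\sqrt t$.
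\end{lemma}

\begin{proof}
The time derivative of the Shannon entropy of $\mu_t$ is $\sum_s\mu(s)\,\mathrm{KL}(\delta_s*\mu_t\,\|\,\mu_t)$. Each term is nonincreasing in $t$, by the data processing inequality. The entropy is at most $\log|G|$, so $\mathrm{KL}(\delta_s*\mu_t\,\|\,\mu_t)\le\log|G|/(\mu_*t)\le P^2/t$ for $s\in S$. Now apply Pinsker's inequality and the triangle inequality.
\end{proof}

\subsection{Lifting the walk}
Choose coset representatives $\sigma:H\to B(P)$ with $\sigma(\id)=\id$. Each element of $G/M$ is uniquely of the form $a\sigma(h)$, with $a\in A$ and $h\in H$. The image of $K\cap B(2P+1)$ generates $A$. Apply Lemma~\ref{lem:elem}(c) to it, and let $\varpi:\ZZ^n\to A$ send the standard basis to $b_1,\dots,b_n$. This map is onto, and its kernel $\Lambda$ is a lattice.

For $h\in H$ and $s\in S$, choose $z(h,s)\in\{0,\pm1\}^n$ with $\varpi(z(h,s))=\sigma(h)s\,\sigma(hs)^{-1}M$. Let $h_t$ be the image of $X_t$ in $H$. Let $Z_t\in\ZZ^n$ start at $0$ and jump by $z(h_{t-},s)$ whenever $X$ jumps by $s$. The image of $X_t$ in $G/M$ is then $\varpi(Z_t)\sigma(h_t)$.

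The walk $(h_t)$ has gap at least $P^{-3}$. Let $\mathcal L$ be its generator. For a centered function $f$ from $H$ to a normed space, put $\mathcal Rf:=\int_0^\infty e^{t\mathcal L}f\,dt$. Then $\mathcal{LR}f=-f$, and
\[
\|\mathcal Rf\|_\infty\le\|f\|_\infty\int_0^\infty\min\{1,|G|^{1/2}e^{-t/P^3}\}\,dt\le P^4\|f\|_\infty .
\]
Let $\bar z(h):=\sum_s\mu(s)z(h,s)$, let $v$ be its mean under $\pi_H$, and define
\[
\kappa:=\mathcal R(\bar z-v),\qquad\omega(h,s):=z(h,s)+\kappa(hs)-\kappa(h),\qquad\Sigma_h:=\sum_s\mu(s)\,\omega(h,s)\omega(h,s)^{\mathsf T}.
\]
Let $\Sigma$ be the mean of $\Sigma_h$ under $\pi_H$, and put $\kappa_2:=\mathcal R(\Sigma_\cdot-\Sigma)$. With the Euclidean norm on vectors and the trace norm on matrices,
\begin{equation}\label{eq:corr}
\sum_s\mu(s)\omega(h,s)=v,\qquad|\kappa|,|\omega|=O(P^5),\qquad\|\Sigma\|=O(P^{10}),\qquad\|\kappa_2\|=O(P^{14}).
\end{equation}

Set $\eta:=D^{-1/5}$. Let $W$ be the Brownian motion on $\mathbb T:=\RR^n/\Lambda$ with covariance $\Sigma+\eta\,\mathrm{Id}$ per unit time, started at $0$. After a linear change of coordinates it is a standard Brownian motion on a flat torus.

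\subsection{Gaussian approximation}
For $a\in A$, let $\mathcal C_a$ be the preimage of $a\sigma(H)$ in $G$. These sets partition $G$ into cells of equal size. Write $[x]$ for the point of $\ZZ^n$ with $x\in[x]+[-\frac12,\frac12)^n$. For $\phi:G\to\mathbb C$, define $\tilde\phi:\mathbb T\to\mathbb C$ by letting $\tilde\phi(x)$ be the average of $\phi$ over $\mathcal C_{\varpi([x])}$.

\begin{prop}\label{prop:gauss}
Uniformly over $t\in I$ and over $\phi$ with $|\phi|\le1$,
\[
\E\,\phi(X_t)=\E\,\tilde\phi(W_t+tv)+o(1).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:smooth}, $\|\pi_M*\mu_t-\mu_t\|_\TV\le P^2\sqrt{D/t}=o(1)$. So we may assume that $\phi$ is a function on $G/M$.

Put $w:=\sqrt{\eta t}$, so that $w\ge D^{4/5}$. Let $\xi$ be an independent centered Gaussian vector with covariance $w^2\mathrm{Id}$. The expected word length of $\varpi([\xi])$ is at most $6P^2w$. By Lemma~\ref{lem:smooth}, multiplying by this element on the left changes the law of $X_tM$ by at most $6P^3\sqrt\eta=o(1)$. Hence
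\[
\E\,\phi(X_t)=\E\,\psi(Z_t,h_t)+o(1),\qquad\text{where }\psi(x,h):=\E\,\phi\big(\varpi([x+\xi])\sigma(h)\big).
\]
As a Gaussian convolution of a function bounded by $1$, the function $\psi(\cdot,h)$ has $j$-th derivatives $O(w^{-j})$ in unit directions, for $j\le4$. The constants do not depend on $n$.

Let $\bar\psi(x)$ be the average of $\psi(x,h)$ over $h\in H$. Replacing $Z_t$ by $Z_{t-P^5}$ costs $O(P^6/w)$. Given the past at time $t-P^5$, the law of $h_t$ is within $|G|^{1/2}e^{-P^2}$ of $\pi_H$. Changing $Z_{t-P^5}$ back to $Z_t$, and using \eqref{eq:corr}, we obtain
\begin{equation}\label{eq:avg}
\E\,\phi(X_t)=\E\,\bar\psi(Z'_t+tv)+o(1),\qquad\text{where }Z'_\tau:=Z_\tau-\tau v+\kappa(h_\tau)-\kappa(h_0).
\end{equation}
The process $Z'$ has jumps $\omega(h,s)$ and drift $-v$, so it is a martingale.

We finish with the classical method of perturbed test functions. For $0\le\tau\le t$, let
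\[
f(\tau,x):=\E\,\bar\psi\big(x+tv+\mathcal N(0,(t-\tau)\Sigma)\big),\qquad f_2(\tau,x,h):=\tfrac12\langle\kappa_2(h),\nabla^2f(\tau,x)\rangle .
\]
The function $f$ obeys the same derivative bounds as $\psi$, and $\partial_\tau f=-\frac12\langle\Sigma,\nabla^2f\rangle$. Let $\mathcal A$ be the generator of the process $(\tau,Z'_\tau,h_\tau)$. Taylor's formula and \eqref{eq:corr} give
\begin{align*}
\mathcal Af&=\tfrac12\langle\Sigma_h-\Sigma,\nabla^2f\rangle+O(P^{15}w^{-3}),\\
\mathcal Af_2&=\tfrac12\langle\mathcal L\kappa_2(h),\nabla^2f\rangle+O(P^{19}w^{-3}+P^{24}w^{-4}).
\end{align*}
The main terms cancel, since $\mathcal L\kappa_2(h)=\Sigma-\Sigma_h$. Dynkin's formula for $f+f_2$ yields
\[
|\E f(t,Z'_t)-f(0,0)|=O(tP^{19}w^{-3}+P^{14}w^{-2})=o(1),
\]
where we used $tw^{-3}\le D^{-7/10}P^{5/2}$. Now $f(t,x)=\bar\psi(x+tv)$ and $f(0,0)=\E\,\tilde\phi(W_t+tv)$. Together with \eqref{eq:avg}, this proves the proposition.
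\end{proof}

\subsection{Proof of Theorem \ref{thm:torus}}
Let $t\in I$, and let $V$ be a Gaussian vector with mean $tv$ and covariance $t(\Sigma+\eta\,\mathrm{Id})$. By Proposition~\ref{prop:gauss}, $d_\mu(t)$ is within $o(1)$ of the distance from $\varpi([V])$ to uniformity on $A$. With $U$ independent and uniform on $[-\frac12,\frac12)^n$, the latter equals the distance from $[V]+U$ modulo $\Lambda$ to Haar measure on $\mathbb T$.

If $q$ is the density of $V$, the density of $[V]+U$ is obtained by averaging $q$ over unit cubes. Averaging one coordinate at a time shows that this changes $q$ by at most $\sum_j\|\partial_jq\|_1\le n/w=o(1)$ in $L^1$. Since Haar measure is translation invariant, $d_\mu(t)=d_W(t)+o(1)$ uniformly on $I$. By \eqref{eq:apriori} and the monotonicity of both distances, this extends to all $t\ge0$.

Next take $t:=t_\rel(\mu)$, which lies in $I$. The gap of $W$ is $\gamma=2\pi^2\lambda^{\mathsf T}(\Sigma+\eta\,\mathrm{Id})\lambda$ for some nonzero $\lambda$ in the dual lattice of $\Lambda$. We must show that $t\gamma\ge1-o(1)$, and may assume $t\gamma\le1$. Then $0<|\lambda|\le1/w$, so $\lambda\notin\ZZ^n$.

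Let $\phi$ equal $e^{2\pi i\langle\lambda,z\rangle}$ on $\mathcal C_{\varpi(z)}$. This function has modulus $1$ and mean zero, and $|\tilde\phi(x)-e^{2\pi i\langle\lambda,x\rangle}|=O(\sqrt n/w)$. Left translation by an element of $K$ multiplies $\phi$ by a scalar of modulus $1$. So for $g\in K\sigma(h)$, Lemma~\ref{lem:smooth} and Proposition~\ref{prop:gauss} give
\[
|\E\,\phi(gX_t)|=|\E\,\phi(\sigma(h)X_t)|=|\E\,\phi(X_t)|+o(1)=e^{-t\gamma}+o(1),
\]
uniformly in $g\in G$. The $L^2(\pi)$ norm of the left side is at most $e^{-t/t_\rel(\mu)}=e^{-1}$. Hence $t\gamma\ge1-o(1)$.

Finally, let $\bar\mu$ be the image of $\mu$ in $G/M$. The comparison inequality of \cite[\S5.2]{HHS}, valid for any normal subgroup $M$ of a finite group, states that
\[
t_\rel(\bar\mu)\le t_\rel(\mu)\le\max\Big\{t_\rel(\bar\mu),\ \max_{x\in M}|x|^2/\mu_*\Big\}.
\]
The last term is at most $DP^3$, which is less than $t_\rel(\mu)$ by \eqref{eq:apriori}. So $t_\rel(\mu)=t_\rel(\bar\mu)$.\qed

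\section{Cutoff and consequences}\label{s:cutoff}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}]
A flat torus has non-negative curvature. For its Brownian motion, \cite[Theorem 1]{Sal} gives
\[
t_\mix(W,\ep/2)-t_\mix(W,1-\ep/2)\lesssim_\ep\sqrt{t_\mix(W)\,t_\rel(W)},
\]
with a constant independent of the torus and of its dimension. By Theorem~\ref{thm:torus}, eventually
\[
t_\mix(W,1-\ep/2)\le t_\mix(\mu,1-\ep)\le t_\mix(\mu,\ep)\le t_\mix(W,\ep/2).
\]
That theorem also gives $t_\rel(W)\lesssim t_\rel(\mu)$ and $t_\mix(W)\le t_\mix(\mu,1/8)\le3t_\mix(\mu)$. This proves \eqref{eq:window}, so the product condition implies cutoff. The converse holds for all reversible chains \cite[Chapters 18 and 20]{LP}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mult}]
Put $t:=t_\mix(\mu)$. By \eqref{eq:apriori}, $2t\in I$. We first show that for each $\beta>0$ there is $\beta'>0$ such that, for large $D$ and all $F\subseteq G$,
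\begin{equation}\label{eq:ui}
\mu_{2t}(F)\ge\beta\quad\Longrightarrow\quad\pi(F)\ge\beta'.
\end{equation}
We may assume $F\ne G$. Let $\phi$ be the indicator of $F$, and put $g(x):=\E\,\tilde\phi(x+W_t+2tv)$. The Haar mean of $g$ is $\pi(F)$. By Proposition~\ref{prop:gauss}, $\E\,g(W_t)\ge\beta/2$, and so $\P(g(W_t)\ge\beta/4)\ge\beta/4$.

Let $\Phi$ be the standard normal distribution function. By the Neyman--Pearson lemma for Gaussian shifts, $\Phi^{-1}\circ g$ is $t^{-1/2}$-Lipschitz in the coordinates in which $W$ is standard. By the Gaussian Poincar\'e inequality, $\Phi^{-1}(g(W_t))$ has variance at most $1$. Chebyshev's inequality then gives $\beta''>0$, depending only on $\beta$, with $\P(g(W_t)\ge\beta'')\ge3/4$. Since $d_W(t)\le1/2$ eventually, the set $\{g\ge\beta''\}$ has Haar measure at least $1/4$. Thus \eqref{eq:ui} holds with $\beta'=\beta''/4$.

Suppose there is no cutoff. By Theorem~\ref{thm:cutoff}, $t\le L\,t_\rel(\mu)$ along a subsequence, for some constant $L$. Take $\beta:=e^{-2L}/2$ and $F:=\{x:\mu_{2t}(x)>2\pi(x)/\beta'\}$. Then $\pi(F)<\beta'$, so $\mu_{2t}(F)<\beta$ by \eqref{eq:ui}.

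Let $T$ be convolution by the restriction of $\mu_{2t}$ to $G\setminus F$. Its squared Hilbert--Schmidt norm is $|G|\sum_{x\notin F}\mu_{2t}(x)^2\le2/\beta'$. It differs from convolution by $\mu_{2t}$ by at most $\beta$ in operator norm. On the eigenspace of the gap, convolution by $\mu_{2t}$ is a scalar of size at least $2\beta$, so $\|Tf\|_2\ge\beta\|f\|_2$ there. This eigenspace therefore has dimension at most $2/(\beta'\beta^2)$, which proves the first assertion. The second follows because the eigenspace is invariant under left translations and contains no nonzero constant function.
\end{proof}

\end{document}
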